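\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem*{restated}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Prescribing scalar Riemannian invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{prescribed curvature, renormalized volume coefficients, heat coefficients, second variation, oscillating deformations}

\begin{abstract}
We study which functions on a closed manifold can be realized by a given scalar Riemannian invariant. We extend the existence theorem of Kazdan and Warner from scalar curvature to every invariant, of any order, outside two explicit hyperplanes. The admissible sign is determined by the second variation at the flat metric. Our method also treats the renormalized volume coefficients: for $3\le k\le n/2$, every function that is negative somewhere on a closed $n$-manifold is the coefficient $v_k$ of some metric. In particular, every such manifold has a metric with constant $v_k$. Likewise, in dimension at least three, any one local heat coefficient can be made constant. For the second heat coefficient in dimensions three to six, we determine all the functions that occur.
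\end{abstract}

\maketitle

\section{Introduction}

A basic fact about scalar curvature is that its negativity carries no topological information. By work of Aubin (\cite{Au}) and El\'iasson (\cite{El}), every closed manifold $M$ of dimension $n\ge3$ has a metric of negative scalar curvature. Kazdan and Warner (\cite{KW1,KW2}) then proved that on a connected $M$ the equation
\begin{align}\label{eq:KW}
R_g=f
\end{align}
can be solved for every smooth function $f$ that is negative somewhere.

Scalar curvature is the first member of several infinite families of invariants. The \emph{local heat coefficients} $u_k$ are defined by the expansion of the heat kernel on the diagonal,
\begin{align}
K_g(t,x,x)\sim(4\pi t)^{-n/2}\sum_{k\ge0}u_k(g)(x)\,t^k,\qquad u_1=\tfrac16R .
\end{align}
The \emph{renormalized volume coefficients} $v_k$ come from the volume form of the ambient metric of Fefferman and Graham (\cite{FG,Gr}). If $P$ is the Schouten tensor, then $v_1=\tr P$ and $v_2=\sigma_2(P)$. For $k\ge3$, the coefficient $v_k$ involves $2k-2$ derivatives of the metric. We recall its definition in the appendix.

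It is natural to ask for the analogue of \eqref{eq:KW} for these invariants. Chang and Fang (\cite{CF}) showed that constancy of $v_k$ is a variational condition in a conformal class when $n\ne2k$, which leads to a Yamabe-type problem. As far as we know, for $k\ge3$ it has been open whether a general closed manifold carries any metric with constant $v_k$, or with constant $u_k$.

The earlier results closest to ours are of two kinds. The first kind is local in the space of metrics. Fischer and Marsden (\cite{FM}) used the adjoint of the linearization to prove local surjectivity of scalar curvature, and the second variation to prove local rigidity of flat metrics. Lin and Yuan (\cite{LY}) carried out both steps for the fourth-order $Q$-curvature. Case, Lin and Yuan (\cite{CLY}) treated conformally variational invariants, which include $v_k$. These results realize functions close to the curvature of a given metric.

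The second kind is due to Lohkamp. He showed that scalar curvature can be lowered at will by $C^0$-small deformations (\cite{Lo1,Lo3}), and that the integrated heat coefficients can be made to diverge with alternating signs (\cite{Lo2}).

We give a global existence theorem for general invariants. Let $L$ be a scalar Riemannian invariant of weight $-2k$, as defined in Section 2. Two numbers are attached to it. The first is the coefficient $c$ in
\begin{align}
L=c\,\Delta^{k-1}R+(\text{terms at least quadratic in the curvature}).
\end{align}
For the second, let $\delta$ be the Euclidean metric. Take a unit covector $\xi$ and a trace-free symmetric matrix $H$ with $H\xi=0$ and $|H|=1$. We define $\tau$ by
\begin{align}\label{eq:tau}
\text{mean of }\ L\big(\delta+t\cos(\xi\cdot x)H\big)\ =\ \tau\,t^2+O(t^3),
\end{align}
where the mean is taken over a period. It does not depend on $\xi$ or $H$. For scalar curvature, $c=1$ and $\tau=-\frac18$.

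\begin{theorem}\label{thm:generic}
Let $L$ be a scalar Riemannian invariant with $c\neq0$ and $\tau\neq0$, and let $M$ be a closed connected manifold of dimension $n\ge3$. If $f\in C^\infty(M)$ and $\tau f>0$ at some point, then there is a smooth metric $g$ on $M$ with
$$L(g)=f.$$
If $M$ carries a metric with $\tau L<0$ everywhere, then every $f\in C^\infty(M)$ is realized.
\end{theorem}

Both $c$ and $\tau$ are linear in $L$, so the hypothesis excludes only two hyperplanes in each weight. Neither condition can simply be dropped. For $L=\Delta R$ we have $\tau=0$, and no positive or negative function occurs. For $L=|\nabla Rm|^2$ we have $c=0$, and only nonnegative functions occur.

The coefficients $v_k$ with $k\ge 2$ have $c=0$. To reach them, we need the following notion. Let $r$ be the highest order of a derivative of the metric in $L$. Let $\Gamma_g$ be the linearization of $L$ at $g$, and let $\sigma_g(\xi)$ be its symbol of order $r$. This is a linear form on symmetric $2$-tensors. Put
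$$\mathcal T_\xi:=\{H\in S^2T^*_xM:\ \tr_gH=0,\ H(\xi^\sharp,\cdot)=0\}.$$

\begin{definition}
Suppose $r>k$. A smooth metric $g$ is \emph{$L$-regular} if
\begin{itemize}
\item $\sigma_g(\xi)\ne0$ for every nonzero $\xi\in T^*M$;
\item the restriction of $\sigma_g(\xi)$ to $\mathcal T_\xi$ is either zero for all such $\xi$, or nonzero for all such $\xi$.
\end{itemize}
\end{definition}

Our main tool is a deformation theorem. It allows changes of $L$ of arbitrary size in the direction of $\tau$, and it makes no assumption on $\ker\Gamma_g^*$.

\begin{theorem}\label{thm:deform}
Suppose $r>k$ and $\tau\ne0$. Let $g$ be an $L$-regular metric on a closed manifold $M$ of dimension $n\ge3$. Let $\chi\in C^\infty(M)$ be positive, and let $p>2n$.
\begin{enumerate}
\item There is $\kappa>0$ such that every $f\in C^\infty(M)$ with $\|f-L(g)-\tau\chi\|_{L^p}<\kappa$ equals $L(\hat g)$ for some smooth metric $\hat g$.
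\item There are smooth metrics $g_N$, bounded in $W^{k,p}$ and converging to $g$ in $C^{k-1}$, with $L(g_N)=L(g)+\tau\chi$.
\end{enumerate}
\end{theorem}

For the two families above we obtain the following.

\begin{theorem}\label{thm:vk}
Let $M$ be a closed connected $n$-manifold and let $3\le k\le n/2$. Every smooth function that is negative somewhere equals $v_k(g)$ for some smooth metric $g$. In particular, $M$ has a metric with $v_k\equiv-1$. If $M$ has a metric with $v_k>0$, for example a positive Einstein metric, then every smooth function is realized.
\end{theorem}

\begin{theorem}\label{thm:heat}
Let $M$ be a closed connected manifold of dimension $n\ge3$ and let $k\ge1$. Every smooth $f$ with $(-1)^kf>0$ somewhere equals $u_k(g)$ for some smooth metric $g$. In particular, $M$ has a metric with $u_k\equiv(-1)^k$.
\end{theorem}

In low dimensions this gives a complete answer for $u_2$.

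\begin{corollary}\label{cor:u2}
Let $M$ be closed and connected with $3\le n\le6$. A smooth function $f$ is the second heat coefficient of a metric on $M$ if and only if one of the following holds:
\begin{itemize}
\item $f$ is positive somewhere;
\item $f\equiv0$, $n\le5$, and $M$ admits a flat metric;
\item $f\equiv0$, $n=6$, and $M$ admits a locally conformally flat metric with $R\equiv0$.
\end{itemize}
\end{corollary}

On the other hand, the direction of the deformation in Theorem \ref{thm:deform} cannot be reversed. The next result is in the spirit of Gromov's $C^0$-limit theorem for scalar curvature (\cite{Gro}), although it assumes a uniform Sobolev bound.

\begin{theorem}\label{thm:rigid}
Suppose $c\ne0$ and $p>2n$. Let $g_j$ be smooth metrics with $L(g_j)=f$ that are bounded in $W^{k,p}$ and converge in $C^{k-1}$ to a smooth metric $g$. Then $\tau\,(f-L(g))\ge0$.
\end{theorem}

We do not determine in general which manifolds admit a metric with $\tau L\le0$. For $L=R$, this is the existence problem for nonnegative scalar curvature. Our deformations also change the conformal class, so they do not solve the Yamabe-type problem for $v_k$.

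The proof adds rapid oscillations to the metric, as in the work of Nash (\cite{Na}) and in the high-frequency limit of general relativity (\cite{Bu}). Their second-order effect produces the term $\tau\chi$. We then correct the error exactly, in a negative Sobolev space. High frequencies are corrected with $\Gamma_g^*$, as in \cite{FM,LY}. Low frequencies are corrected by varying the amplitude of the oscillations, and this removes the obstruction coming from $\ker\Gamma_g^*$.

Section 2 fixes notation. Section 3 writes an arbitrary invariant in divergence form and computes the effect of oscillations. Theorems \ref{thm:deform} and \ref{thm:generic} are proved in Section 4, and Theorem \ref{thm:rigid} in Section 5. Section 6 contains the proofs of Theorems \ref{thm:vk} and \ref{thm:heat} and of Corollary \ref{cor:u2}. The appendix collects the facts about $v_k$ that we use.

\section{Notations and conventions}

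Throughout, $M$ is a closed manifold of dimension $n\ge3$, and $\Delta=g^{ij}\nabla_i\nabla_j$.

A \emph{scalar Riemannian invariant of weight $-2k$}, with $k\ge1$, is a real linear combination of complete contractions of tensors
$$\nabla^{m_1}Rm\otimes\cdots\otimes\nabla^{m_d}Rm,\qquad \sum_i(m_i+2)=2k .$$
It commutes with diffeomorphisms and satisfies $L(\lambda^2g)=\lambda^{-2k}L(g)$. In any chart it is a sum of monomials
\begin{align}\label{eq:monomial}
a(g)\,\partial^{\alpha_1}g\cdots\partial^{\alpha_d}g,\qquad|\alpha_i|\ge1,\quad\sum_i|\alpha_i|=2k,
\end{align}
where the functions $a$ are smooth and do not depend on the chart. We call $\sum|\alpha_i|$ the \emph{total order} of a monomial.

We write $\partial^kg$ for the array of derivatives of order exactly $k$, and $j^{k-1}g$ for those of order at most $k-1$. The symbol $\sigma_g(\xi)H$ is obtained from the terms of order $r$ in $\Gamma_gh$ by replacing $\partial^\alpha h$ with $\xi^\alpha H$.

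In Sections 3 to 5 we assume $r>k$. We fix $p>2n$ and set
$$s:=r-k\in\{1,\dots,k\},\qquad \|\cdot\|:=\|\cdot\|_{W^{-s,p}(M)} .$$
Norms are defined with a fixed finite atlas, and formulas written in a chart are globalized by a partition of unity. The embeddings
\begin{align}\label{eq:embed}
W^{k,p}\subset C^{k-1},\qquad L^p\subset L^{p/2}\subset W^{-1,p}
\end{align}
are continuous, and the first and last are compact.

\section{Structure of scalar invariants}

We first put $L$ in a form that makes sense for metrics with only $k$ derivatives.

\begin{lemma}\label{lem:div}
In any chart,
\begin{align}\label{eq:div}
L(g)=\sum_{|\beta|\le s}\partial^\beta\big(b_\beta(j^{k-1}g)\,\partial^kg\big)+q(g)(\partial^kg,\partial^kg)+e(j^{k-1}g).
\end{align}
Here $b_\beta$, $q$ and $e$ are smooth, $b_\beta$ takes values in linear forms, and $q$ takes values in symmetric bilinear forms. Each monomial of $b_0(j^{k-1}g)\partial^kg$ and of $e$ has at least three differentiated factors. Moreover,
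\begin{align}\label{eq:symbol}
\sigma_g(\xi)H=\sum_{|\beta|=s}\xi^\beta\,b_\beta(j^{k-1}g)(\xi^{\otimes k}\otimes H).
\end{align}
\end{lemma}

\begin{proof}
A monomial \eqref{eq:monomial} has at most one factor of order $m>k$. In that case write it as $B\,\partial^\gamma U$, where $U$ is a component of $\partial^kg$, $|\gamma|=m-k\le s$, and $B$ has total order $2k-m$. By the Leibniz rule,
$$B\,\partial^\gamma U=\sum_{\beta\le\gamma}(-1)^{|\gamma-\beta|}\binom{\gamma}{\beta}\,\partial^\beta\big(\partial^{\gamma-\beta}B\cdot U\big).$$
The factor $\partial^{\gamma-\beta}B$ has total order $k-|\beta|$. For $\beta\ne0$ it therefore depends only on $j^{k-1}g$.

What remains is a sum of monomials of total order $2k$ whose factors have order at most $k$. Sorting them by whether they have two, one or no factors of order $k$ gives $q$, $b_0$ and $e$. In the last two cases, at least three factors are needed to reach total order $2k$.

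Finally, the terms with $|\beta|=s$ come exactly from $m=r$ and $\beta=\gamma$. This gives \eqref{eq:symbol}.
\end{proof}

By \eqref{eq:embed} and \eqref{eq:div}, $L$ extends to a smooth map from $W^{k,p}$ metrics to $W^{-s,p}$. Its first two derivatives are bounded on each $W^{k,p}$-bounded set of uniformly positive metrics.

Next we identify the quadratic form $q$.

\begin{lemma}\label{lem:q}
The number $\tau$ in \eqref{eq:tau} is independent of $\xi$ and $H$. If $H=H_0+\xi\otimes\eta+\eta\otimes\xi$ with $H_0\in\mathcal T_\xi$, then
\begin{align}\label{eq:q}
\tfrac12\,q(g)(\xi^{\otimes k}\otimes H,\ \xi^{\otimes k}\otimes H)=\tau\,|\xi|_g^{2k}\,|H_0|_g^2 .
\end{align}
\end{lemma}

\begin{proof}
Regard the value of $g$ at a point as a constant metric on $\mathbb R^n$, and apply \eqref{eq:div} to $g+t\cos(\xi\cdot x)H$. The terms with $\beta\ne0$ have mean zero, and the terms $b_0$ and $e$ are $O(t^3)$. So the left side of \eqref{eq:q} is the coefficient of $t^2$ in the mean of $L$. In particular, it is invariant under linear changes of coordinates. By homogeneity we may assume $g=\delta$ and $|\xi|=1$.

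On $\mathcal T_\xi$ we obtain a quadratic form that is invariant under $O(n-1)$. This group acts irreducibly, so the form is a multiple of $|H|^2$. The multiple is the same for all unit $\xi$ by $O(n)$-invariance. This proves the first assertion, and \eqref{eq:q} when $\eta=0$.

For general $\eta$, let $\psi_t(x)=x+t\sin(\xi\cdot x)\,\eta^\sharp$. Then
$$\psi_t^*\big(\delta+t\cos(\xi\cdot x)H_0\big)=\delta+t\cos(\xi\cdot x)H+O(t^2),$$
with a periodic remainder. The linearization of $L$ at $\delta$ is a divergence, so this remainder changes the mean of $L$ only by $O(t^3)$. The linearized scalar curvature of both waves vanishes, so $L=O(t^2)$ for both. Hence the means with respect to Lebesgue measure and Riemannian measure agree up to $O(t^3)$. The Riemannian mean is invariant under $\psi_t$, and \eqref{eq:q} follows.
\end{proof}

\begin{lemma}\label{lem:c}
If $c\ne0$, then $r=2k$ and every metric is $L$-regular. The kernel of $\sigma_g(\xi)$ consists of the tensors $H_0+\xi\otimes\eta+\eta\otimes\xi$ with $H_0\in\mathcal T_\xi$.
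\end{lemma}

\begin{proof}
Only $c\,\Delta^{k-1}R$ contains derivatives of order $2k$. Thus
$$\sigma_g(\xi)H=c\,|\xi|^{2k-2}\big(H(\xi^\sharp,\xi^\sharp)-|\xi|^2\tr_gH\big).$$
This is a nonzero multiple of the trace of $H$ on $\xi^\perp$.
\end{proof}

Now fix an $L$-regular metric $g$ and a smooth function $\chi>0$. We construct the oscillations.

Cover $M$ by finitely many coordinate balls $U_j$. Choose $\varphi_j\in C_c^\infty(U_j)$ with $\sum\varphi_j^2=1$. Let $\theta_j$ be a positive constant multiple of the first coordinate on $U_j$. If these constants increase fast enough with $j$, then
\begin{align}\label{eq:nonres}
d(\theta_j\pm\theta_l)\ne0\quad\text{on }\operatorname{supp}\varphi_j\cap\operatorname{supp}\varphi_l,\qquad j\ne l .
\end{align}
Put $\xi_j=d\theta_j$. Since $\dim\mathcal T_{\xi_j}\ge2$, regularity implies that $\mathcal T_{\xi_j}\cap\ker\sigma_g(\xi_j)$ is a smooth vector bundle of positive rank over the ball $U_j$. Choose a smooth section $H_j$ with $|H_j|_g=|\xi_j|_g^{-k}$.

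Let $\mathcal A\subset C^{2k}(M)$ be an open ball centered at $\chi$, so small that $a\ge\frac12\min\chi$ for all $a\in\mathcal A$. For $a\in\mathcal A$ and $N\ge1$, define
\begin{align}
h_N(a):=N^{-k}\sqrt a\,\sum_j\varphi_j\cos(N\theta_j)\,H_j .
\end{align}
The map $h_N:\mathcal A\to C^k$ and its first two derivatives are bounded uniformly in $N$. Also $\|h_N(a)\|_{C^{k-1}}=O(N^{-1})$, so $g+h_N(a)$ is a metric for large $N$.

\begin{proposition}\label{prop:wave}
Let $\Psi_N(a):=L\big(g+h_N(a)\big)-L(g)-\tau a$. Then $\|\Psi_N(a)\|=O(N^{-1})$ uniformly on $\mathcal A$. On the concentric ball of half the radius, the derivative $D\Psi_N:C^{2k}\to W^{-s,p}$ has norm $O(N^{-1/2})$.
\end{proposition}

\begin{proof}
If $d\theta\ne0$ on the support of $\psi$, integration by parts gives
\begin{align}\label{eq:osc}
\|\psi e^{iN\theta}\|_{W^{-l,p}}\le CN^{-l}\|\psi\|_{C^l}.
\end{align}
Write $h=h_N(a)$. In a chart,
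\begin{align}\label{eq:dkh}
\partial^kh=\sqrt a\sum_j\varphi_j\cos\big(N\theta_j+\tfrac{k\pi}2\big)\,\xi_j^{\otimes k}\otimes H_j+O(N^{-1}),
\end{align}
with a uniformly bounded error. Evaluating the coefficients in \eqref{eq:div} at $g$ rather than at $g+h$ costs $O(N^{-1})$ in $W^{-s,p}$. Up to such an error,
$$L(g+h)-L(g)=\sum_{|\beta|\le s}\partial^\beta\big(b_\beta\,\partial^kh\big)+2q(\partial^kg,\partial^kh)+q(\partial^kh,\partial^kh),$$
where the coefficients are now smooth functions on the chart.

By \eqref{eq:osc} with $l=1$, the terms with $|\beta|<s$ and the term $2q(\partial^kg,\partial^kh)$ are $O(N^{-1})$ in $W^{-s,p}$.

In the terms with $|\beta|=s$, insert the leading part of \eqref{eq:dkh} and expand $\partial^\beta$ by the Leibniz rule. The result is a sum of terms $N^i\psi e^{\pm iN\theta_j}$ with $i\le s$ and $\psi$ bounded in $C^s$. By \eqref{eq:symbol}, the coefficient of $N^s$ is a multiple of $\sigma_g(\xi_j)H_j=0$. So these terms are $O(N^{-1})$ by \eqref{eq:osc} with $l=s$.

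In $q(\partial^kh,\partial^kh)$, the phases $2N\theta_j$ and $N(\theta_j\pm\theta_l)$, $j\ne l$, contribute $O(N^{-1})$ by \eqref{eq:nonres} and \eqref{eq:osc}. By Lemma \ref{lem:q}, the remaining part is
$$\frac a2\sum_j\varphi_j^2\,q(\xi_j^{\otimes k}\otimes H_j,\ \xi_j^{\otimes k}\otimes H_j)=\tau a .$$
This proves the first assertion.

The second derivative of $\Psi_N$ is bounded on $\mathcal A$ uniformly in $N$. Taylor's formula with increments of size $N^{-1/2}$ gives the second assertion.
\end{proof}

\section{Deformations of scalar invariants}

We keep $g$, $\chi$ and $\mathcal A$ as above, and write $\Gamma=\Gamma_g$. In this section, constants $C_0,C_1,\dots$ depend only on $L$, $p$ and the choices made so far.

We need two preliminary results. The first provides a right inverse of $\Gamma$ on high frequencies. Let $S=e^{\varepsilon\Delta_g}$, where $0<\varepsilon<1$.

\begin{lemma}\label{lem:inverse}
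For each $\varepsilon$ there are bounded operators $G:W^{-s,p}\to W^{k,p}$ and $\Pi:W^{-s,p}\to C^\infty(M)$ such that
$$\Gamma G+\Pi=I,$$
and every $Gz$ has the form $\Gamma^*u$ with $u\in W^{k+r,p}$. There are a constant $C_0$ independent of $\varepsilon$, and numbers $\omega(\varepsilon)\to0$ as $\varepsilon\to0$, such that
\begin{align}
\|(I-S)z\|&\le C_0\|z\|,&\|Gz\|_{W^{k,p}}&\le C_0\|(I-S)z\|,\label{eq:G1}\\
\|(I-S)y\|&\le\omega(\varepsilon)\|y\|_{L^p},&\|Gz\|_{C^{k-1}}&\le\omega(\varepsilon)\|z\|.\label{eq:G2}
\end{align}
\end{lemma}

\begin{proof}
Since $\sigma_g(\xi)\ne0$, the operator $\Gamma\Gamma^*$ is scalar, elliptic and formally self-adjoint of order $2r$. Let $\pi$ be the $L^2$-projection onto its kernel, which is finite-dimensional and consists of smooth functions. Note that $k+r-2r=-s$. So the Green operator $E$ maps $W^{-s,p}$ to $W^{k+r,p}$ and satisfies $\Gamma\Gamma^*E=I-\pi$. Put
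$$G:=\Gamma^*E\,(I-S),\qquad\Pi:=S+\pi(I-S).$$
Then $\Gamma G+\Pi=I$.

The operators $S$ are uniformly bounded on $W^{-s,p}$, which gives \eqref{eq:G1}. As $\varepsilon\to0$, both $I-S$ and its adjoint tend to zero strongly. Composing with a compact operator on either side therefore gives convergence in norm. We apply this to $L^p\subset W^{-s,p}$ and to $\Gamma^*E:W^{-s,p}\to C^{k-1}$, and obtain \eqref{eq:G2}.
\end{proof}

The second result compares $\Gamma$ with the linearization at an oscillating metric.

\begin{lemma}\label{lem:compare}
Let $\gamma=g+h_N(a)$ with $a\in\mathcal A$ and $N$ large. Then $\Gamma_\gamma-\Gamma=T_1+T_2$, where
$$\|T_1v\|\le C_1\big(\|v\|_{C^{k-1}}+N^{-1}\|v\|_{W^{k,p}}\big),\qquad\|T_2v\|_{L^p}\le C_1\|v\|_{W^{k,p}} .$$
\end{lemma}

\begin{proof}
Linearize \eqref{eq:div} at $\gamma$ and at $g$. Let $T_2v$ be the difference of the two terms $2q(\partial^k\gamma,\partial^kv)$ and $2q(\partial^kg,\partial^kv)$. Since $\gamma$ is bounded in $C^k$, the estimate for $T_2$ holds.

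Every other term is $\partial^\beta$, with $|\beta|\le s$, of an expression of one of two kinds. The first kind is linear in $j^{k-1}v$ and has uniformly bounded coefficients. The second is $\big(b_\beta(j^{k-1}\gamma)-b_\beta(j^{k-1}g)\big)\partial^kv$, whose coefficient is $O(N^{-1})$.
\end{proof}

The operator $T_2$ is not small. However, we will only apply it to high frequencies, and its output is essentially of low frequency. A weighted norm makes use of this.

\begin{restated}[Theorem \ref{thm:deform}]
Suppose $r>k$, $\tau\ne0$, $g$ is $L$-regular and $\chi>0$. Every smooth $f$ sufficiently close to $L(g)+\tau\chi$ in $L^p$ is realized by a smooth metric. The function $L(g)+\tau\chi$ itself is realized by smooth metrics that are bounded in $W^{k,p}$ and converge to $g$ in $C^{k-1}$.
\end{restated}

\begin{proof}
We choose parameters $\vartheta$, $\varepsilon$, $\rho$ and $N$, in this order. For $0<\vartheta<1$, equip $W^{-s,p}$ with the equivalent norm
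$$\|z\|_*:=\|(I-S)z\|+\vartheta\|z\| .$$

\emph{Step 1: choice of $\vartheta$ and $\varepsilon$.}
Let $\gamma$ be as in Lemma \ref{lem:compare}. By \eqref{eq:G1} and \eqref{eq:G2},
\begin{align*}
\|T_2Gz\|_*&\le C_2\big(\omega(\varepsilon)+\vartheta\big)\|(I-S)z\|\le C_2\big(\omega(\varepsilon)+\vartheta\big)\|z\|_*,\\
\|T_1Gz\|_*&\le C_2\big(\omega(\varepsilon)+N^{-1}\big)\|z\|\le C_2\vartheta^{-1}\big(\omega(\varepsilon)+N^{-1}\big)\|z\|_* ,
\end{align*}
where $C_2$ is independent of $\vartheta$, $\varepsilon$ and $N$. Fix $\vartheta$ small, and then fix $\varepsilon$ small. For all large $N$ and all $a\in\mathcal A$ we then have
\begin{align}\label{eq:quarter}
\|(\Gamma_\gamma-\Gamma)Gz\|_*\le\tfrac14\|z\|_* .
\end{align}

\emph{Step 2: the contraction.}
For $\|z\|_*\le\rho$, put
$$a_z:=\chi+\tau^{-1}\Pi z,\qquad\gamma_z:=g+h_N(a_z),\qquad\hat g_z:=\gamma_z+Gz .$$
If $\rho$ is small and $N$ is large, then $a_z$ lies in the half ball of Proposition \ref{prop:wave}, and $\hat g_z$ is a metric of class $W^{k,p}$. Define
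$$\Phi(z):=L(\hat g_z)-L(g)-\tau\chi-z .$$
Since $z=\Pi z+\Gamma Gz$, we have
$$\Phi(z)=\Psi_N(a_z)+\big[L(\gamma_z+Gz)-L(\gamma_z)-\Gamma Gz\big].$$
Differentiate in the direction $\dot z$, and write $\dot\gamma$ for the corresponding derivative of $\gamma_z$. Then
$$D\Phi(z)\dot z=\tau^{-1}D\Psi_N(a_z)\Pi\dot z+\big(\Gamma_{\hat g_z}-\Gamma_{\gamma_z}\big)(\dot\gamma+G\dot z)+(\Gamma_{\gamma_z}-\Gamma)G\dot z .$$

We estimate the three terms in the norm $\|\cdot\|_*$.
\begin{itemize}
\item The first is at most $CN^{-1/2}\|\dot z\|_*$, by Proposition \ref{prop:wave}.
\item The second is at most $C\rho\|\dot z\|_*$. Indeed, $\|Gz\|_{W^{k,p}}\le C\rho$, $\|\dot\gamma\|_{C^k}\le C\|\dot z\|_*$, and the second derivative of $L$ is bounded.
\item The third is at most $\frac14\|\dot z\|_*$, by \eqref{eq:quarter}.
\end{itemize}
Here $C$ depends on $\vartheta$ and $\varepsilon$, but not on $\rho$ or $N$. Fix $\rho$ small. For all large $N$, the map $\Phi$ is then $\frac12$-Lipschitz on the ball $\|z\|_*\le\rho$. Also $\|\Phi(0)\|_*=\|\Psi_N(\chi)\|_*=O(N^{-1})$.

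Let $y:=f-L(g)-\tau\chi$. Choose $\kappa$ so that $\|y\|_{L^p}<\kappa$ implies $\|y\|_*\le\rho/4$. For large $N$, the map $z\mapsto y-\Phi(z)$ is a contraction of the ball into itself. Its fixed point satisfies
$$L(\hat g_z)=f,\qquad\|z\|_*\le2\|y\|_*+O(N^{-1}).$$
If $y=0$, then $Gz\to0$ in $W^{k,p}$ as $N\to\infty$. In that case $\hat g_z$ is bounded in $W^{k,p}$ and tends to $g$ in $C^{k-1}$.

\emph{Step 3: smoothness.}
The metric $\gamma_z$ is smooth, because $\Pi z$ is smooth. Write $Gz=\Gamma^*u$ with $u\in W^{k+r,p}$. By \eqref{eq:div}, in a chart the equation $L(\gamma_z+\Gamma^*u)=f$ reads
\begin{align}\label{eq:elliptic}
\sum_{|\beta|=s}\ \sum_{|\alpha|=k+r}\partial^\beta\big(A_{\beta\alpha}\,\partial^\alpha u\big)=\sum_{|\beta|\le s}\partial^\beta F_\beta .
\end{align}
The coefficients $A_{\beta\alpha}$, and the $F_\beta$ with $|\beta|=s$, are smooth functions of $x$ and $j^{k+r-1}u$. The other $F_\beta$ depend in addition on $\partial^{k+r}u$, as polynomials of degree at most two.

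Up to sign, the symbol of the left side is $\sigma_{\hat g_z}(\xi)\,\sigma_g(\xi)^*$. By \eqref{eq:symbol}, it is close to $|\sigma_g(\xi)|^2$ on the unit sphere bundle when $\hat g_z$ is $C^{k-1}$-close to $g$. We may assume this by our choice of $\rho$ and $N$. Thus \eqref{eq:elliptic} is a scalar elliptic equation of order $2r$.

Let $\mu=1-2n/p>0$. The $A_{\beta\alpha}$ and the $F_\beta$ with $|\beta|=s$ lie in $C^{0,\mu}$. The other $F_\beta$ lie in $L^{p/2}$, so each is locally the divergence of a $C^{0,\mu}$ vector field. Interior Schauder theory for equations in divergence form (\cite{ADN}) gives $u\in C^{k+r,\mu}$.

Suppose $u\in C^{m,\mu}$ with $m\ge k+r$. Then the $A_{\beta\alpha}$ and the $F_\beta$ with $|\beta|=s$ lie in $C^{m-k-r+1,\mu}$, and the other $F_\beta$ lie in $C^{m-k-r,\mu}$. The same theory gives $u\in C^{m+1,\mu}$. Hence $u$ and $\hat g_z$ are smooth.
\end{proof}

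We now pass to global existence by composing with diffeomorphisms, following Kazdan and Warner (\cite{KW2}).

\begin{corollary}\label{cor:global}
Suppose $r>k$ and $\tau\ne0$. Let $M$ be connected and carry an $L$-regular metric $g$. Then every smooth $f$ with $\tau f>0$ somewhere is realized by $L$. If moreover $\tau L(g)<0$ everywhere, then every smooth $f$ is realized.
\end{corollary}

\begin{proof}
Replacing $L$ and $f$ by their negatives if necessary, assume $\tau>0$. Regularity is unchanged by scaling the metric.

Let $f(x_0)>0$. Enlarge $g$ by a constant factor so that $L(g)<f(x_0)$ everywhere, and put $\chi=\tau^{-1}(f(x_0)-L(g))$. By Theorem \ref{thm:deform}, every smooth function that is sufficiently $L^p$-close to the constant $f(x_0)$ is realized.

Choose a Morse function whose only local maximum is $x_0$, and let $\phi_t$ be its gradient flow. Then $\phi_t(x)\to x_0$ for almost every $x$. By dominated convergence, $f\circ\phi_t\to f(x_0)$ in $L^p$. For large $t$ there is thus a metric $\hat g$ with $L(\hat g)=f\circ\phi_t$. The metric $(\phi_t^{-1})^*\hat g$ realizes $f$.

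If $L(g)<0$ and $f$ is arbitrary, shrink $g$ by a constant factor so that $L(g)<f$. Then apply Theorem \ref{thm:deform} with $\chi=\tau^{-1}(f-L(g))$.
\end{proof}

Theorem \ref{thm:generic} follows from Corollary \ref{cor:global} and Lemma \ref{lem:c}.

\section{Rigidity in the opposite direction}

We use the following form of compensated compactness.

\begin{theorem}[Tartar \cite{Ta}, G\'erard \cite{Ge}]\label{thm:cc}
Let $U_j\rightharpoonup0$ weakly in $L^2_{loc}(\Omega;\mathbb R^d)$. Let $D_1,\dots,D_l$ be linear differential operators with smooth real coefficients, of orders $m_1,\dots,m_l$, such that each sequence $D_iU_j$ is precompact in $W^{-m_i,2}_{loc}$. Let $B(x)$ be a continuous family of quadratic forms. Suppose that for all $x$ and all $\xi\ne0$, the form $B(x)$ is nonnegative on the common kernel of the principal symbols of the $D_i$ at $(x,\xi)$. Then every distributional limit of $B(U_j)$ is nonnegative.
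\end{theorem}

\begin{restated}[Theorem \ref{thm:rigid}]
Suppose $c\ne0$. If smooth metrics $g_j$ with $L(g_j)=f$ are bounded in $W^{k,p}$ and converge in $C^{k-1}$ to a smooth metric $g$, then $\tau(f-L(g))\ge0$.
\end{restated}

\begin{proof}
Here $s=k$. Work in a chart and put $U_j=\partial^k(g_j-g)$. This sequence tends weakly to zero in $L^p$. By \eqref{eq:div} and \eqref{eq:embed},
$$f-L(g)=\sum_{|\beta|=k}\partial^\beta\big(b_\beta(j^{k-1}g)U_j\big)+q(g)(U_j,U_j)+o(1)\quad\text{in }W^{-k,p}_{loc}.$$
The quadratic term is bounded in $L^{p/2}$, hence precompact in $W^{-k,p}_{loc}$. The first sum is therefore precompact as well. It tends weakly to zero, so $q(g)(U_j,U_j)\to f-L(g)$ as distributions.

We apply Theorem \ref{thm:cc} with two operators. One is the first sum above. The other is the first-order system which expresses that $U_j$ is an array of $k$-th derivatives, and which annihilates $U_j$. Their symbols have common kernel
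$$\{\xi^{\otimes k}\otimes H:\ \sigma_g(\xi)H=0\}.$$
On this space $\tau q\ge0$, by Lemmas \ref{lem:q} and \ref{lem:c}. Hence $\tau(f-L(g))\ge0$.
\end{proof}

\section{Renormalized volume coefficients and heat coefficients}

It remains to verify the hypotheses for the two families. We begin with $v_k$, using the notation of the appendix.

\begin{proposition}\label{prop:vk}
Let $3\le k\le n/2$. Then $v_k$ has order $r=2k-2>k$, and $\tau<0$. The $v_k$-regular metrics contain a $C^\infty$-open and dense set of metrics on $M$.
\end{proposition}

\begin{proof}
Let $h=\cos(\xi\cdot x)H$ on $\mathbb R^n$, with $H\in\mathcal T_\xi$. Linearize \eqref{eq:amb1} at the flat metric in the direction $h$. The equation preserves the multiples of $h$, on which it reduces to
$$\rho\,h_\rho''-\big(\tfrac n2-1\big)h_\rho'-\tfrac12\Delta h_\rho=0 .$$
For $j<n/2$, the linearization of the coefficient $g_{(j)}$ is therefore
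\begin{align}\label{eq:mj}
m_j|\xi|^{2j}h,\qquad m_j:=\Big(2^j\,j!\prod_{i=1}^j\big(\tfrac n2-i\big)\Big)^{-1}>0 .
\end{align}

Take $|\xi|=|H|=1$. For the metric $\delta+th$, we have $\ell_1=\tr P=O(t^2)$, and $\ell_j=O(t^2)$ for $j\ge2$ by \eqref{eq:ell}. So $v_k=\ell_k+O(t^4)$. Averaging the coefficient of $\rho^{k-2}$ in \eqref{eq:ell} gives
$$\tau=-\frac1{8k(k-1)}\sum_{i=1}^{k-1}i\,(k-i)\,m_i\,m_{k-i}<0 .$$

For an arbitrary metric, \eqref{eq:ell} shows that
$$v_k=-\frac1k\langle P,g_{(k-1)}\rangle+\big(\text{a polynomial in }g^{-1},g_{(1)},\dots,g_{(k-2)}\big).$$
The tensor $g_{(j)}$ has total order $2j$. Its terms of order exactly $2j$ are thus linear, and their symbol is the same as at the flat metric. Hence $r=2k-2$. By \eqref{eq:mj},
$$\sigma_g(\xi)H=(-1)^k\,\frac{m_{k-1}}k\,|\xi|^{2k-2}\,\langle P,H\rangle\qquad\text{for }H\in\mathcal T_\xi .$$
So $g$ is regular as soon as the restriction of $P$ to each hyperplane $\xi^\perp$ is not a multiple of the metric.

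This condition fails at a point exactly when $P=\lambda g+\xi\otimes\eta+\eta\otimes\xi$ for some $\lambda$, $\xi$ and $\eta$. Such tensors form a closed semialgebraic set of dimension at most $2n$. Its codimension among symmetric tensors is at least $n(n-3)/2$, which exceeds $n$ because $n\ge6$. The Schouten tensor is a submersive function of the $2$-jet of the metric. By Thom's jet transversality theorem, an open and dense set of metrics avoids this set at every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vk}]
The first assertion follows from Proposition \ref{prop:vk} and Corollary \ref{cor:global}. A metric with $v_k>0$ can be perturbed to a regular metric with $v_k>0$, and the second part of Corollary \ref{cor:global} then applies. An Einstein metric with $P=\lambda g$ has $v_k=\binom nk\lambda^k$.
\end{proof}

For the heat coefficients, the required terms are known.

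\begin{theorem}[Gilkey \cite{Gi}; Branson, Gilkey and {\O}rsted \cite{BGO}]\label{thm:bgo}
The coefficient $u_k$ is a scalar Riemannian invariant of weight $-2k$, with linear term
$$\frac{k\cdot k!}{(2k+1)!}\,\Delta^{k-1}R .$$
For $k\ge3$, on a closed manifold and modulo terms at least cubic in the curvature,
$$\int u_k\,dv_g=\frac{(-1)^k}{2^{k+1}\cdot1\cdot3\cdots(2k+1)}\int\Big((k^2-k-1)|\nabla^{k-2}R|^2+2|\nabla^{k-2}Ric|^2\Big)dv_g .$$
\end{theorem}

We also use the classical formula
\begin{align}\label{eq:u2}
360\,u_2=12\Delta R+5R^2-2|Ric|^2+2|Rm|^2 .
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
By Theorem \ref{thm:bgo}, $c\ne0$. Consider $\delta+t\cos(x^1)H$ on a flat torus, where $H\in\mathcal T_{dx^1}$ and $|H|=1$. To first order in $t$,
$$R=0,\qquad Ric=\tfrac t2\cos(x^1)H,$$
and to second order $|Rm|^2=4|Ric|^2$. Since $u_k=O(t^2)$, the volume form does not affect the coefficient of $t^2$ in the mean. Theorem \ref{thm:bgo} for $k\ge3$, formula \eqref{eq:u2} for $k=2$, and $u_1=R/6$ all give
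$$\tau=\frac{(-1)^k}{2^{k+3}\cdot1\cdot3\cdots(2k+1)} .$$
Now apply Theorem \ref{thm:generic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:u2}]
Functions that are positive somewhere are realized, by Theorem \ref{thm:heat}. Let $W$ be the Weyl tensor and $\mathring{Ric}$ the trace-free Ricci tensor. Then \eqref{eq:u2} becomes
$$360\,u_2=12\Delta R+2|W|^2+\frac{2(6-n)}{n-2}|\mathring{Ric}|^2+\Big(5-\frac2n+\frac4{n(n-1)}\Big)R^2 .$$
If $u_2\le0$ and $n\le6$, integration gives $W=0$ and $R=0$. When $n\le5$ it also gives $\mathring{Ric}=0$. Conversely, metrics with these properties have $u_2\equiv0$.
\end{proof}

\appendix
\section{The ambient expansion}

We recall the definition of $v_k$ from \cite{FG,Gr}. In normal form, the ambient metric of $(M^n,g)$ is
$$2\rho\,dt^2+2t\,dt\,d\rho+t^2g_\rho,\qquad g_\rho\sim g+\sum_{j\ge1}g_{(j)}\rho^j .$$
Let a prime denote $\partial_\rho$, and take traces and norms with respect to $g_\rho$. The Ricci-flat condition includes the equations
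\begin{gather}
\rho\,g_\rho''-\rho\,g_\rho'g_\rho^{-1}g_\rho'+\tfrac\rho2(\tr g_\rho')\,g_\rho'-\big(\tfrac n2-1\big)g_\rho'-\tfrac12(\tr g_\rho')\,g_\rho+Ric(g_\rho)=0,\label{eq:amb1}\\
\tr g_\rho''=\tfrac12|g_\rho'|^2 .\label{eq:amb2}
\end{gather}
They are imposed to infinite order when $n$ is odd, and modulo $O(\rho^{n/2-1})$ when $n$ is even. For $j<n/2$, they determine $g_{(j)}$ as a natural tensor of total order $2j$, starting with $g_{(1)}=2P$. For even $n$ they also determine the trace of $g_{(n/2)}$.

For $k\le n/2$, the renormalized volume coefficients $v_k$ and the auxiliary coefficients $\ell_k$ are defined by
$$\Big(\frac{\det g_\rho}{\det g}\Big)^{1/2}=e^{\ell(\rho)}\sim1+\sum_{k\ge1}v_k\,\rho^k,\qquad\ell(\rho)\sim\sum_{k\ge1}\ell_k\,\rho^k .$$
Since $\ell'=\frac12\tr g_\rho'$, equation \eqref{eq:amb2} gives
\begin{align}\label{eq:ell}
\ell_1=\tr P,\qquad\ell''=-\tfrac14|g_\rho'|^2 .
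\end{align}
For an Einstein metric with $P=\lambda g$, the solution is $g_\rho=(1+\lambda\rho)^2g$. This gives $v_k=\binom nk\lambda^k$.

\end{document}
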